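\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{dof}{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cB}{\mathcal B}
\newcommand{\pf}{\noindent{\bf Proof:} }

\begin{document}

\begin{center}
{\LARGE The asymptotic cone of the Hitchin moduli space}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We determine the large scale geometry of Hitchin's hyper-K\"ahler metric on the moduli space of stable Higgs bundles of coprime rank and degree. The result holds in every rank, in every genus at least two, and in all directions, including those over the discriminant. The moduli space has a unique tangent cone at infinity. It is the metric completion of the conic special K\"ahler manifold formed by the regular values of the Hitchin map, and it is homeomorphic to the whole Hitchin base. More precisely, the Hitchin map preserves distances in a ball of radius $R$ up to an error $O(R^{1-\delta})$. We deduce an exact asymptotic formula for the volume of balls. The proof applies to a general class of conic Lagrangian fibrations and uses no approximate solutions of Hitchin's equations.
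\end{abstract}

\noindent
{\small {\it Key words}: special K\"ahler manifolds, Higgs bundles, Lagrangian fibrations, tangent cones at infinity.\\
{\it MSC}: 53C26, 53C23, 14H60}

\section*{Introduction}

The moduli space $M$ of stable Higgs bundles of coprime rank and degree on a compact Riemann surface carries a complete hyper-K\"ahler metric \cite{H1}. The Hitchin map $p:M\to B=\C^n$ fibres it by complex Lagrangian tori \cite{H2}. The set $B^0$ of regular values is a special K\"ahler manifold \cite{DW,F}, and this structure defines a second, semi-flat, hyper-K\"ahler metric over $B^0$. Gaiotto, Moore and Neitzke \cite{GMN} predicted that the two metrics approach each other at infinity. Along rays in $B^0$ this is now a theorem, by the work of Mazzeo, Swoboda, Weiss and Witt \cite{MSWW}, Dumas and Neitzke \cite{DN}, Fredrickson \cite{Fr} and Mochizuki \cite{Mo}. In rank two there are also results along certain strata of the discriminant \cite{HHL}. For a parabolic moduli space of real dimension four, whose discriminant is bounded, the entire end is described in \cite{FMSW}.

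In higher dimensions the discriminant extends to infinity. Estimates along rays do not control the region above it. In particular they give no sharp lower bound for the distance between two regular fibres, because a minimal geodesic could pass through that region. To the best of our knowledge, the tangent cone at infinity of $M$ has remained unknown.

The aim of this paper is to determine it. We show that the special K\"ahler distance on $B^0$ extends to a complete metric $d_B$ on $B$, which makes $B$ a metric cone. Our main result (Theorems \ref{main} and \ref{higgs}) is that there are constants $C,\delta>0$ with
\begin{equation}\label{intro}
\big|\,d_M(x,y)-d_B(p(x),p(y))\,\big|\ \le\ C\,\big(1+r(x)+r(y)\big)^{1-\delta}
\end{equation}
for {\it all} $x,y\in M$. Here $r$ is the distance from a fixed point. Thus $(B,d_B)$ is the unique tangent cone at infinity. It also follows that $r$ is asymptotic to the $L^2$-norm of the Higgs field, and that a ball of radius $R$ has volume asymptotic to an explicit multiple of $R^{2n}$.

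The cone structure of $B^0$ can be expressed through the extrinsic description of special geometry due to Alekseevsky, Cort\'es and Devchand \cite{ACD}. The affine coordinates of a special K\"ahler manifold are the real parts of a holomorphic immersion $\phi$ into $\C^{2n}$, and the metric is induced by a constant Hermitian form $\gamma$. In the conic case the image is a cone. The function $\gamma(\phi,\phi)$ is then at the same time a K\"ahler potential and the squared distance from the vertex. For the Hitchin base this function can be written down across the discriminant, and it controls the singularities of the metric there. On the total space, the torus action on the fibres is generated by real parts of holomorphic functions, which are harmonic for Hitchin's metric.

In section 1 we show that the special K\"ahler metric and its inverse are both exact mean values of the hyper-K\"ahler metric over the fibres, with respect to two different measures. The first identity gives the upper bound for $d_M$ in (\ref{intro}) and the second gives the lower bound. Being exact, they remain useful arbitrarily close to the singular fibres. In section 2 we combine them with comparison geometry to prove (\ref{intro}) for a class of conic Lagrangian fibrations. In section 3 we check that the Hitchin map belongs to this class.

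The corresponding problem for {\it compact} hyper-K\"ahler manifolds with shrinking fibres was solved by Gross and Wilson \cite{GW}, Gross, Tosatti and Zhang \cite{GTZ}, and Tosatti and Zhang \cite{TZ}; see also \cite{STZ}. Those proofs rely on global estimates for the complex Monge--Amp\`ere equation on a compact manifold, which we do not use. We borrow two devices from that subject. One is the passage from a H\"older potential to a H\"older distance, as in \cite{L}. The other is the use of the segment inequality to turn integral gradient bounds into distance bounds, as in \cite{LT}.

\section{Special geometry of Lagrangian fibrations}

\subsection{The base as a special K\"ahler manifold}

Let $(M,g,I,J,K)$ be a connected hyper-K\"ahler manifold of real dimension $4n$. We put $\omega=g(I\cdot,\cdot)$ and $\Omega=\omega_J+i\omega_K$. The word holomorphic always refers to $I$. Recall that $g$ is Ricci-flat.

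\begin{dof}
A {\sf Lagrangian fibration} is a proper surjective holomorphic map $p:M\to B$ onto a complex $n$-fold, whose regular fibres are connected and Lagrangian for $\Omega$.
\end{dof}

The critical values form a proper analytic subset $S\subset B$. We write $B^0=B\setminus S$ and $M_b=p^{-1}(b)$.

We recall the action-angle description of $p$, see \cite{DW,F}. For $b\in B^0$ and a real covector $\eta\in T_b^*B$, define $X_\eta$ along $M_b$ by $\iota_{X_\eta}\omega_J=p^*\eta$. These vector fields are tangent to $M_b$, are holomorphic and commute. They satisfy
\[ X_{\eta\circ I}=IX_\eta\,,\qquad |X_\eta|=|p^*\eta|\,. \]
Their flows make $M_b$ a principal homogeneous space of a complex torus $T_b^*B/\Lambda_b$. The local sections of the lattice bundle $\Lambda$ are real parts of closed holomorphic 1-forms. So near each point of $B^0$ there is a holomorphic map
\[ \phi=(Z^1,\ldots,Z^{2n}) \]
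to $\C^{2n}$ such that the differentials of the functions $a^i={\rm Re}\,Z^i$ form a basis of $\Lambda$.

The volume $v=\int_{M_b}\omega^n/n!$ of a regular fibre does not depend on $b$. The fibre carries two probability measures: the translation invariant measure $m_b$ and the normalised Riemannian volume $\sigma_b$. For $x\in M_b$ we put
\[ h_x(\eta,\eta')=g_x(p^*\eta,p^*\eta')=g_x(X_\eta,X_{\eta'})\,,\qquad
\bar h_b=\int_{M_b}h_x\,dm_b(x)\,. \]
These are Hermitian scalar products on $T^*_bB$. Let $g_B$ be the metric on $B^0$ dual to $\bar h$, with K\"ahler form $\omega_B$ and volume $\vol_B$. The next statement is known \cite{DW,F,ACD}; we include it to fix the normalisation.

\begin{prop}\label{sk}
The metric $g_B$ is special K\"ahler, with affine coordinates $a^i$. Locally $g_B={\rm Re}\,\phi^*\gamma$ for a constant Hermitian form $\gamma$ on $\C^{2n}$.
\end{prop}

\pf Via $\eta\mapsto X_\eta$, the form $\bar h_b$ is a flat K\"ahler metric on $M_b$. Its K\"ahler form $\bar\omega$ is the average of $\omega|_{M_b}$ over all translations, so the two forms are cohomologous. Hence
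\[ \bar h(da^i\circ I,da^j)=\bar\omega(X_{da^i},X_{da^j}) \]
is a period of $\omega$, and is constant. It follows that $\omega_B=\sum c_{ij}\,da^i\wedge da^j$ with a constant skew matrix $(c_{ij})$. The forms $da^i\circ I$ are closed, so the structure is special K\"ahler by \cite[Corollary 1]{ACD}. As $\omega_B$ has type $(1,1)$, it equals $\frac12\sum c_{ij}\,dZ^i\wedge d\bar Z^j$. This is the last assertion, with $\gamma$ given by the matrix $(-ic_{jk})$. $\Box$

\subsection{Mean values over the fibres}

For $\xi\in T_bB^0$ let $\xi^H$ be the lift of $\xi$ orthogonal to $M_b$. Since $p$ is proper, these lifts define a horizontal transport of the fibres along paths in $B^0$.

\begin{prop}\label{mean}
\begin{enumerate}
\item[(i)] Over $B^0$ we have $\vol_g=v\int m_b\,d\vol_B(b)$. In particular, $p_*\vol_g=v\,\vol_B$.
\item[(ii)] For $\eta\in T_b^*B^0$ and $\xi\in T_bB^0$,
\[ \int_{M_b}|p^*\eta|^2\,dm_b=|\eta|^2_{g_B}\,,\qquad
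\int_{M_b}|\xi^H|^2\,d\sigma_b=|\xi|^2_{g_B}\,. \]
\item[(iii)] Horizontal transport preserves the measures $\sigma_b$. Every piecewise smooth path in $B^0$ has a horizontal lift whose length is at most the $g_B$-length of the path.
\end{enumerate}
\end{prop}

\pf (i) Complete the $a^i$ by angle coordinates $\vartheta_i\in\R/\mathbb Z$ to Darboux coordinates for $\omega_J$. Then $\vol_g=da\,d\vartheta$ and $m_b=d\vartheta$. The flat torus $(M_b,\bar h_b)$ has volume $v$, so $\det\big(\bar h(da^i,da^j)\big)=v^2$. Thus $\vol_B=v^{-1}da$.

(ii) The first identity is the definition of $g_B$. For the second, define a translation invariant 1-form $\hat\xi$ on $M_b$ by $\hat\xi(X_\eta)=\eta(\xi)$. At $x\in M_b$, both $|\xi^H|^2$ and $|\hat\xi|^2$ equal $h_x^{-1}(\xi,\xi)$. On $M_b$ we have
\[ |\hat\xi|^2\,\omega^n=n\,(\hat\xi\circ I)\wedge\hat\xi\wedge\omega^{n-1}\,. \]
The forms $\hat\xi$ and $\hat\xi\circ I$ are closed. So the integral is unchanged when $\omega$ is replaced by $\bar\omega$, and its normalised value is $\bar h_b^{-1}(\xi,\xi)$.

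(iii) The fibres are complex submanifolds, hence minimal. A normal deformation of a minimal submanifold preserves its volume form to first order, which proves the first claim. By (ii) and the Cauchy--Schwarz inequality, the mean length of the horizontal lifts of a path $c$ is
\[ \int\!\!\int|\dot c^H|\,d\sigma_{c(\tau)}\,d\tau\ \le\ \int|\dot c|_{g_B}\,d\tau\,. \]
Some lift is at most as long as the mean. $\Box$

\medskip\noindent
{\bf Remark 1:} The second identity in (ii) is the description of $g_B$ as an $L^2$-metric on a moduli space of complex Lagrangian submanifolds \cite{H3}. The two measures in (ii) are in general different.

Since $p^{-1}(S)$ has measure zero, we regard $\vol_B$ as a locally finite measure on $B$ which vanishes on $S$.

\section{Conic fibrations}

\subsection{The extrinsic description of the base}

\begin{dof}
A Lagrangian fibration $p:M\to B=\C^n$ is called {\sf conic} if there is a holomorphic $\C^*$-action $\psi_\lambda$ on $M$ with
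\[ \psi_\lambda^*\Omega=\lambda\Omega\,,\qquad p\circ\psi_\lambda=\lambda\cdot p\,. \]
Here $\lambda\cdot z=(\lambda^{w_1}z^1,\ldots,\lambda^{w_n}z^n)$ for some positive integers $w_i$.
\end{dof}

From now on $p$ is conic. Let $E$ be the generator of the flow $z\mapsto e^\tau\cdot z$, and put $\rho=|E|_{g_B}$ on $B^0$.

\begin{prop}\label{conic}
The map $\phi$ can be chosen so that $\phi(\lambda\cdot b)=\lambda\phi(b)$ for $\lambda$ near $1$. Then $\rho^2=\gamma(\phi,\phi)$. Moreover
\[ \lambda^*g_B=|\lambda|^2g_B\,,\qquad \omega_B=\tfrac i2\,\partial\bar\partial\rho^2\,,\qquad E={\rm grad}\,\tfrac12\rho^2\,. \]
In particular $(B^0,g_B)$ is a Riemannian cone with radial function $\rho$.
\end{prop}

\pf Identify a $(1,0)$-covector $\zeta$ with its real part, so that $\iota_{X_\zeta}\Omega=p^*\zeta$. From $\psi_\lambda^*\Omega=\lambda\Omega$ we get
\begin{equation}\label{push}
(\psi_\lambda)_*X_{\lambda^*\zeta}=X_{\lambda\zeta}\,.
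\end{equation}
So $\lambda^{-1}\lambda^*dZ^i$ is a section of $\Lambda$. By continuity in $\lambda$ it equals $dZ^i$. After replacing $Z^i$ by $dZ^i(E)$, which has the same differential, the map $\phi$ is homogeneous of degree one. Then $d\phi(E)=\phi$, and all the formulas follow from $g_B={\rm Re}\,\phi^*\gamma$. $\Box$

\medskip
Thus $B^0$ is a conic K\"ahler manifold in the sense of \cite{ACD}. We shall need polynomial bounds for its degeneration along $S$. Let $g_0$ be the Euclidean metric of $B$, and let $P\subset B$ be a closed ball centred at $0$. Choose a holomorphic function $D\not\equiv0$ on $B$ which vanishes on $S$ and satisfies $|D|\le1$ on $P$.

\begin{lemma}\label{loj}
There are constants $C,N,\theta>0$ with the following properties.
\begin{enumerate}
\item[(i)] $C^{-1}g_0\le g_B\le C|D|^{-N}g_0$ on $P\setminus S$.
\item[(ii)] For $b\in P\setminus S$ the flat torus $(T_b^*B/\Lambda_b,g_0)$ has diameter at most $C|D(b)|^{-N}$.
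\item[(iii)] $\vol_B\{b\in P:|D(b)|<s\}\le Cs^\theta$ for all $s>0$.
\end{enumerate}
\end{lemma}

\pf (i) The form $h_x$ is defined at every point of $M$, and it is bounded above on the compact set $p^{-1}(P)$. In local holomorphic coordinates its complex determinant is comparable to the sum of the squared moduli of the maximal minors of $dp$. The function $D\circ p$ vanishes on the common zeros of these minors. By the Nullstellensatz, $\det h_x\ge C^{-1}|D(p(x))|^N$ on $p^{-1}(P)$ for some $N$. Hence the eigenvalues of $h_x$ lie between $C^{-1}|D|^N$ and $C$. The same holds for $\bar h$.

(ii) The torus has volume $v$ with respect to $\bar h_b$. By (i), its Euclidean volume is at most $C|D(b)|^{-nN}$.

Next we bound the lengths of lattice vectors from below. For a constant covector $\eta$ the field $X_\eta$ is defined on all of $M$, and its $C^1$-norm near $p^{-1}(P)$ is at most $C|\eta|$. If $0\ne\eta\in\Lambda_b$, then $X_\eta$ has a nonconstant orbit $c$ of period one. If $|\eta|$ is small, this orbit lies in one of finitely many fixed charts. There $\int_0^1\dot c=0$ and $|\ddot c|\le C|\eta||\dot c|$. This gives $\max|\dot c|\le C|\eta|\max|\dot c|$, so $|\eta|\ge C^{-1}$.

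The injectivity radius of the torus is therefore bounded below. Placing disjoint balls along a minimal geodesic, we see that its diameter is at most a constant times its volume. Now enlarge $N$.

(iii) For small $\theta>0$ the function $|D\circ p|^{-\theta}$ is integrable over $p^{-1}(P)$. The claim follows from Proposition \ref{mean}(i) and Chebyshev's inequality. $\Box$

\subsection{The completed cone}

Fix a point $o\in M$ and put $r=d_M(o,\cdot)$.

\begin{dof}\label{tame}
A conic Lagrangian fibration is called {\sf tame} if $g$ is complete and
\begin{enumerate}
\item[(a)] $|z^i\circ p|\le C(1+r)^{w_i}$ on $M$ for $i=1,\ldots,n$,
\item[(b)] $\rho^2$ extends to a function on $B$ which is locally H\"older continuous, with some exponent $\alpha\in(0,1]$.
\end{enumerate}
\end{dof}

Let $d_B$ be the Riemannian distance of $(B^0,g_B)$.

\begin{thm}\label{compl}
For a tame fibration, $d_B$ extends continuously to a complete metric on $B$. On every bounded set,
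\begin{equation}\label{holder}
C^{-1}|b-b'|\le d_B(b,b')\le C|b-b'|^{\alpha/2}\,.
\end{equation}
The space $(B,d_B)$ is a metric cone with vertex $0$, and $d_B(0,b)=\rho(b)$. Moreover
\begin{equation}\label{unit}
\vol_B\{\rho\le1\}=\frac{\pi^n}{n!\,w_1\cdots w_n}\,.
\end{equation}
\end{thm}

\pf The function $\rho^2$ is continuous on $B$ and plurisubharmonic on $B^0$, so it is plurisubharmonic on $B$. Let $U_s$ be a Euclidean ball of radius $s\le1$ with centre $b$ in a bounded set. Pair the measure $\Delta(\rho^2-\rho^2(b))$ with a cut-off function for $U_s\subset U_{2s}$. By (b) this gives
\[ \int_{U_s\setminus S}{\rm tr}_{g_0}g_B\ \le\ Cs^{2n-2+\alpha}\,, \]
where the integral is with respect to Lebesgue measure.

Let $f=\min(d_B(b_0,\cdot),L)$, where $b_0\in B^0$ and $L>0$. This function is locally Lipschitz on $B^0$, and $|df|^2_{g_0}\le{\rm tr}_{g_0}g_B$ almost everywhere. Almost every line parallel to a real coordinate axis misses $S$, so $f\in W^{1,2}_{\rm loc}(B)$. Its Dirichlet integral over $U_s$ is at most $Cs^{2n-2+\alpha}$. By Morrey's lemma \cite[Theorem 7.19]{GT}, $f$ is H\"older continuous with exponent $\alpha/2$, with a constant independent of $b_0$ and $L$. This proves the upper bound in (\ref{holder}) on $B^0$, so $d_B$ extends to $B$. The lower bound follows from Lemma \ref{loj}(i), applied to a larger ball.

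By Proposition \ref{conic}, $|d\rho|=1$ and the ray from $0$ to $b\in B^0$ has length $\rho(b)$. Hence $d_B(0,\cdot)=\rho$. This function is continuous, homogeneous and positive away from $0$, so it is proper. Therefore $(B,d_B)$ is complete. Being the completion of a Riemannian cone, it is a metric cone.

To prove (\ref{unit}), pull back by the map $u\mapsto(u_1^{w_1},\ldots,u_n^{w_n})$, which has degree $w_1\cdots w_n$. The pull-back $\tilde\rho$ satisfies $\tilde\rho(\lambda u)=|\lambda|\tilde\rho(u)$. Off a conic analytic subset, $\tilde\rho^2$ is the potential of a K\"ahler cone. So $T=\frac i\pi\partial\bar\partial\log\tilde\rho$ descends to a positive form on the complement of an analytic subset of $\C P^{n-1}$. It extends to a closed positive current in the hyperplane class, with continuous local potentials. The measure $T^{n-1}$ has mass one and does not charge analytic subsets \cite{BT}. Integration along the complex lines through $0$ shows that $\{\tilde\rho\le1\}$ has volume $\frac{\pi^n}{n!}\int T^{n-1}=\frac{\pi^n}{n!}$. $\Box$

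\subsection{The asymptotic cone}

\begin{thm}\label{main}
Let $p:M\to B$ be a tame conic Lagrangian fibration. There are constants $C>0$ and $\delta\in(0,1)$ such that for all $x,y\in M$
\[ \big|\,d_M(x,y)-d_B(p(x),p(y))\,\big|\le C\big(1+r(x)+r(y)\big)^{1-\delta}\,. \]
\end{thm}

We use three standard facts about a complete manifold of dimension $4n$ with nonnegative Ricci curvature. Their constants depend only on $n$.
\begin{itemize}
\item {\it Volume comparison.} $\vol\,B(x,\epsilon)\ge(\epsilon/R)^{4n}\,\vol\,B(x,R)$ for $\epsilon\le R$.
\item {\it Gradient estimate} \cite{CY}. A harmonic function $u$ on $B(o,2R)$ satisfies $|du|\le CR^{-1}\sup|u|$ on $B(o,R)$.
\item {\it Segment inequality} \cite[Theorem 2.11]{CC}. If $e\ge0$ is measurable and $A,A'\subset B(o,R)$, then
\[ \int_{A\times A'}\Big(\int_{c_{xy}}e\Big)\,dx\,dy\ \le\ CR\,(\vol\,A+\vol\,A')\int_{B(o,2R)}e\,. \]
Here $c_{xy}$ is the minimal geodesic from $x$ to $y$, which is unique for almost all pairs.
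\end{itemize}

For $t\ge1$ we put
\[ g_t=t^{-2}g\,,\qquad p_t=t^{-1}\cdot p\,,\qquad \nu_t=v^{-1}t^{-2n}\,\vol_g\,. \]
Let $d_t$ be the distance of $g_t$, and let $\cB_t(R)$ be its ball of radius $R$ about $o$. Until the end of the proof, norms on $M$ refer to $g_t$, and constants are independent of $t$.

Define the matrix-valued function $h^t(\eta,\eta')=g_t(p_t^*\eta,p_t^*\eta')$ on $M$, where $\eta,\eta'$ are constant covectors on $B$. Propositions \ref{mean} and \ref{conic} give the following.
\begin{enumerate}
\item[(1)] The measure $\nu_t$ is the integral, with respect to $\vol_B$, of the invariant probability measures on the fibres $p_t^{-1}(b)$.
\item[(2)] The mean value of $h^t$ over $p_t^{-1}(b)$, for the invariant measure, is $\bar h_b$.
\item[(3)] Every path in $B^0$ has a $p_t$-lift whose $g_t$-length is at most its $g_B$-length.
\item[(4)] The torus $T^*_bB/\Lambda_b$ acts simply transitively on $p_t^{-1}(b)$, with generators $X^t_\eta=(\psi_t)_*X_\eta$. By (\ref{push}), $|X^t_\eta|=t^{-1}|p_t^*\eta|$.
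\end{enumerate}
The proof of the theorem rests on three lemmas.

\begin{lemma}\label{boch}
There is a closed ball $P\subset B$ which contains $p_t(\cB_t(20))$ for all $t\ge1$. Moreover
\[ |dp_t|\le C\ \mbox{ on }\cB_t(10)\,,\qquad \int_{\cB_t(5)}|dh^t|^2\,d\nu_t\le C\,. \]
\end{lemma}

\pf The first claim is condition (a) of Definition \ref{tame}. Each real component $u$ of $p_t$ is the real part of a holomorphic function, so it is harmonic. The gradient estimate gives the second claim.

Bochner's formula reads $\frac12\Delta|du|^2=|\nabla du|^2$. Let $\chi$ be a cut-off function for $\cB_t(5)\subset\cB_t(10)$ with $|d\chi|\le1$. Integration by parts gives
\[ \int\chi^2|\nabla du|^2\,d\nu_t\le4\int|d\chi|^2|du|^2\,d\nu_t\le C\,\nu_t(\cB_t(10))\le C\,\vol_B(P)\,. \]
Finally, $|dh^t|\le C|dp_t||\nabla dp_t|$. $\Box$

\medskip
Apply Lemma \ref{loj} to this ball $P$, and define
\[ Q=\{b\in P:|D(b)|\ge t^{-1/(4N)}\}\,,\qquad \kappa=\min\Big(\frac{\theta}{4N},\frac12\Big)\,. \]
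On $Q$ we have $g_B\le Ct^{1/4}g_0$, and the tori $(T_b^*B/\Lambda_b,g_0)$ have diameter at most $Ct^{1/4}$. Also
\begin{equation}\label{bad}
\vol_B(P\setminus Q)\le Ct^{-\kappa}\,.
\end{equation}

\begin{lemma}\label{thin}
Let $t$ be large, and let $G$ be the union of the fibres $p_t^{-1}(b)$, $b\in Q$, which meet $\cB_t(4)$. Each of these fibres lies in $\cB_t(5)$ and has $d_t$-diameter at most $Ct^{-3/4}$. Moreover
\[ \int_G|h^t-\bar h\circ p_t|\,d\nu_t\le Ct^{-3/4}\,, \]
where matrices are measured with $g_0$.
\end{lemma}

\pf Choose a point of the fibre in $\cB_t(4)$. Any other point of the fibre is its image under the time one flow of some $X^t_\eta$ with $|\eta|\le Ct^{1/4}$. As long as the orbit stays in $\cB_t(5)$, its speed is at most $C|\eta|/t\le Ct^{-3/4}$, by (4) and Lemma \ref{boch}. For large $t$ it therefore cannot leave $\cB_t(5)$. This proves the first two claims.

A flat torus of diameter $\ell$ has first eigenvalue at least $\pi^2/\ell^2$. Apply this to $(T_b^*B/\Lambda_b,g_0)$, and use (2) and (4). With respect to the invariant probability measure $m$ on the fibre,
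\[ \int|h^t-\bar h_b|^2\,dm\ \le\ Ct^{1/2}\sum_j\int|X^t_{\eta_j}h^t|^2\,dm\ \le\ Ct^{-3/2}\int|dh^t|^2\,dm\,. \]
Here $(\eta_j)$ is a $g_0$-orthonormal basis. Integrate over $b$ using (1), and apply Lemma \ref{boch}. The result follows from the Cauchy--Schwarz inequality, since $\nu_t(G)\le\vol_B(P)$. $\Box$

\begin{lemma}\label{noncoll}
For large $t$, every $d_t$-ball of radius $\epsilon\le1$ with centre in $\cB_t(1)$ has $\nu_t$-measure at least $C^{-1}\epsilon^{4n}$.
\end{lemma}

\pf Fix a closed ball $U\subset P\setminus\{D=0\}$ on which $\rho\le\frac12$. For large $t$ it lies in $Q$. For $b\in U$, the ray from $b$ to $t\cdot b$ has $g_B$-length at most $t/2$. By Proposition \ref{mean}(iii) it has a $p$-lift of $g$-length at most $t/2$. This lift starts in the compact set $p^{-1}(U)$. So $p_t^{-1}(b)$ meets $\cB_t(\frac34)$ for large $t$.

By Lemma \ref{thin}, $p_t^{-1}(U)\subset\cB_t(1)$. Hence $\nu_t(\cB_t(1))\ge\vol_B(U)>0$. Now apply volume comparison with $R=2$. $\Box$

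\medskip\noindent
{\bf Proof} (of Theorem \ref{main}): Put $t=1+r(x)+r(y)$, so that $x,y\in\cB_t(1)$. We may assume that $t$ is large, since both distances are bounded on bounded sets. Let $\epsilon=t^{-\kappa/(8n)}$. We shall show that
\begin{equation}\label{goal}
|d_t(x,y)-d_B(p_t(x),p_t(y))|\le C\epsilon^{\alpha/2}\,.
\end{equation}
By homogeneity this is the theorem, with $\delta=\alpha\kappa/(16n)$.

Let $A$ and $A'$ be the $d_t$-balls of radius $\epsilon$ about $x$ and $y$. By Lemma \ref{noncoll},
\begin{equation}\label{balls}
\nu_t(A)\,,\ \nu_t(A')\ \ge\ C^{-1}t^{-\kappa/2}\,.
\end{equation}
By Lemma \ref{boch} and (\ref{holder}), the sets $p_t(A)$ and $p_t(A')$ have $d_B$-diameter at most $C\epsilon^{\alpha/2}$. So it is enough to prove each of the two inequalities in (\ref{goal}) for {\it one} pair of points in $A\times A'$.

\smallskip
{\it The upper bound for $d_t$.} Comparing (\ref{bad}) with (\ref{balls}), we find $x'\in A$ and $y'\in A'$ which lie over $Q$. By (3), every path in $B^0$ from $p_t(x')$ to $p_t(y')$ has a lift which is no longer than the path. The lift begins in the fibre of $x'$ and ends in the fibre of $y'$. Lemma \ref{thin} gives
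\[ d_t(x',y')\le d_B(p_t(x'),p_t(y'))+Ct^{-3/4}\,. \]

\smallskip
{\it The lower bound for $d_t$.} Put $f=d_B(p_t(x),\cdot)$ and $u=f\circ p_t$. The function $f$ is locally Lipschitz on $B^0$, with $\bar h(df,df)\le1$ almost everywhere. Define
\[ e=\max(|du|-1,0) \]
almost everywhere on $M$. Over $Q$ we have $|df|^2_{g_0}\le Ct^{1/4}$. Wherever $e>0$ over $Q$, it follows that
\[ e\le|du|^2-1\le(h^t-\bar h)(df,df)\le Ct^{1/4}|h^t-\bar h|\,. \]
Lemma \ref{thin} now gives $\int_Ge\,d\nu_t\le Ct^{-1/2}$.

Over $P\setminus Q$ we use the exact identity (2). The mean value of $|du|^2$ over almost every fibre is $\bar h(df,df)\le1$. Thus
\[ \int_{p_t^{-1}(P\setminus Q)}e\,d\nu_t\le\int_{p_t^{-1}(P\setminus Q)}|du|\,d\nu_t\le\vol_B(P\setminus Q)\,. \]
Together with (\ref{bad}) we obtain
\[ \int_{\cB_t(4)}e\,d\nu_t\le Ct^{-\kappa}\,. \]

The set $p^{-1}(S)$ is a countable union of submanifolds of real codimension at least two. Polar coordinates about a point outside it show that, for almost all $(x',y')$, the geodesic $c_{x'y'}$ avoids $p^{-1}(S)$. They also show that $u$ is differentiable at almost every point of almost every such geodesic. For these pairs,
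\[ u(y')-u(x')\le d_t(x',y')+\int_{c_{x'y'}}e\,. \]
By the segment inequality and (\ref{balls}), the mean value of the last integral over $A\times A'$ is at most
\[ C\Big(\frac1{\nu_t(A)}+\frac1{\nu_t(A')}\Big)\,t^{-\kappa}\le Ct^{-\kappa/2}\,. \]
Choose a pair for which the integral is at most this mean. Since
\[ u(y')-u(x')\ge d_B(p_t(x),p_t(y))-C\epsilon^{\alpha/2}\,, \]
we obtain the second inequality in (\ref{goal}). $\Box$

\begin{cor}\label{cor}
Let $p:M\to B$ be a tame conic Lagrangian fibration.
\begin{enumerate}
\item[(i)] As $t\to\infty$, the spaces $(M,t^{-2}g,\nu_t,o)$ converge to $(B,d_B,\vol_B,0)$ in the pointed measured Gromov--Hausdorff sense. In particular the tangent cone at infinity is unique, is a metric cone, and is homeomorphic to $\C^n$.
\item[(ii)] $r=\rho\circ p+O\big((1+\rho\circ p)^{1-\delta}\big)$. Every fibre $M_b$, singular or not, has $d_M$-diameter at most $C(1+\rho(b))^{1-\delta}$.
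\item[(iii)] As $R\to\infty$,
\[ \vol_g\,B(o,R)=\frac{\pi^n\,v}{n!\,w_1\cdots w_n}\,R^{2n}+O(R^{2n-\delta})\,. \]
\end{enumerate}
\end{cor}

\pf Taking $y=o$ in Theorem \ref{main} gives $|r-\rho\circ p|\le C(1+r)^{1-\delta}$. So $1+r$ and $1+\rho\circ p$ are comparable, and (ii) follows.

The maps $p_t$ are surjective and satisfy $(p_t)_*\nu_t=\vol_B$. On each ball their distortion tends to zero. Together with (ii), this proves (i).

By (ii), the ball $B(o,R)$ lies between the two sets $\{\rho\circ p\le R\pm CR^{1-\delta}\}$. Their volumes are given by Proposition \ref{mean}(i), homogeneity and (\ref{unit}). This proves (iii). $\Box$

\section{The moduli space of Higgs bundles}

Let $\Sigma$ be a compact Riemann surface of genus $q\ge2$, with a fixed conformal metric. Let $M$ be the moduli space of stable Higgs bundles $(\mathcal E,\Phi)$ of rank $k\ge2$ and of a fixed degree prime to $k$. We also allow the variant in which $\det\mathcal E$ is fixed and ${\rm tr}\,\Phi=0$.

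We recall the following facts from \cite{H1,H2,N,S}. Each point of $M$ is represented by a solution $(A,\Phi)$ of Hitchin's equations. The $L^2$-metric $g$ is hyper-K\"ahler, and $M$ is connected. We normalise $g$ so that a variation $\dot\Phi$ contributes $\|\dot\Phi\|^2=\int_\Sigma|\dot\Phi|^2$. The coefficients of the characteristic polynomial of $\Phi$ define a Lagrangian fibration
\[ p:M\to B=\bigoplus_jH^0(\Sigma,K_\Sigma^j)\,. \]
The sum runs over $1\le j\le k$, or over $2\le j\le k$ if the determinant is fixed. This fibration is conic for the action $\Phi\mapsto\lambda\Phi$, and the summand $H^0(\Sigma,K_\Sigma^j)$ has weight $j$.

Let $E_M$ be the generator of $\Phi\mapsto e^\tau\Phi$. It is the orthogonal projection of the variation $(\dot A,\dot\Phi)=(0,\Phi)$ to the tangent space of $M$. Hence
\begin{equation}\label{grad}
E_M={\rm grad}\,\tfrac12\|\Phi\|^2\,,\qquad |E_M|\le\|\Phi\|\,.
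\end{equation}

For $b\in B$ let $\lambda_1,\ldots,\lambda_k$ be the roots of the corresponding polynomial. They form a multivalued 1-form on $\Sigma$. We put
\[ F(b)=\int_\Sigma\sum_{i=1}^k|\lambda_i|^2\,. \]
It is known that $F$ is, up to a constant factor, a potential for the special K\"ahler metric \cite{BH,H4}. We give a direct proof, which also determines the factor.

\begin{prop}\label{pot}
On $M$ we have $0\le\|\Phi\|-\sqrt{F\circ p}\le C$. On $B^0$ we have $\rho^2=F$.
\end{prop}

\pf Apply the Weitzenb\"ock formula to the holomorphic section $\Phi$ of ${\rm End}\,\mathcal E\otimes K_\Sigma$. By Hitchin's equations, the curvature of ${\rm End}\,\mathcal E$ contributes a negative multiple of $|[\Phi,\Phi^*]|^2$. The curvature of $K_\Sigma$ contributes at most $C|\Phi|^2$. As in \cite{H1,S}, this gives
\[ \int_\Sigma|[\Phi,\Phi^*]|^2\le C\|\Phi\|^2\,. \]
By the inequalities of Schur and Henrici \cite{He}, we have pointwise
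\[ 0\le|\Phi|^2-\sum_i|\lambda_i|^2\le C_k\,|[\Phi,\Phi^*]|\,. \]
Integrating, $0\le\|\Phi\|^2-F\circ p\le C\|\Phi\|$. This proves the first claim.

For $b\in B^0$ put $\mu(b)=\frac12\int_{M_b}\|\Phi\|^2\,d\sigma_b$. The horizontal part of $E_M$ is $E^H$. By (\ref{grad}) and Proposition \ref{mean}(ii),(iii),
\[ d\mu(E)=\int_{M_b}g(E_M,E^H)\,d\sigma_b=\int_{M_b}|E^H|^2\,d\sigma_b=\rho^2(b)\,. \]
Therefore $\mu(t\cdot b)=\mu(b)+\frac12(t^2-1)\rho^2(b)$. On the other hand, the first claim gives $\mu(t\cdot b)=\frac12t^2F(b)+O(t)$. Letting $t\to\infty$, we obtain $\rho^2=F$. $\Box$

\begin{thm}\label{higgs}
The Hitchin map is a tame conic Lagrangian fibration. Consequently:
\begin{enumerate}
\item[(i)] The estimate (\ref{intro}) holds for all $x,y\in M$.
\item[(ii)] The unique tangent cone at infinity of $(M,g)$ is the Hitchin base $B$ with the completed special K\"ahler metric. The distance from the vertex is $\sqrt F$.
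\item[(iii)] The distance of $(A,\Phi)$ from a fixed point is $\|\Phi\|+O\big((1+\|\Phi\|)^{1-\delta}\big)$.
\item[(iv)] With $n=\dim_\C B$ and $v$ the volume of a regular fibre,
\[ \vol_g\,B(o,R)=\frac{\pi^n\,v}{n!}\,\prod_{j=2}^kj^{-(2j-1)(q-1)}\;R^{2n}+O(R^{2n-\delta})\,. \]
\end{enumerate}
\end{thm}

\pf The function $F$ is continuous, positive away from $0$, and satisfies $F(\lambda\cdot b)=|\lambda|^2F(b)$. Hence $|z^i|\le CF^{w_i/2}$ on $B$. Since $F\circ p\le\|\Phi\|^2$ and $p$ is proper, the function $\|\Phi\|$ is proper on $M$. By (\ref{grad}) it is 1-Lipschitz. So $g$ is complete and
\[ |z^i\circ p|\le C\|\Phi\|^{w_i}\le C(1+r)^{w_i}\,. \]
This is condition (a).

The unordered roots of a monic polynomial of degree $k$ depend on its coefficients in a locally H\"older continuous way, with exponent $1/k$. Thus $F$ is locally H\"older continuous on $B$. By Proposition \ref{pot}, condition (b) holds with $\alpha=1/k$.

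Statements (i)--(iv) now follow from Theorems \ref{compl} and \ref{main}, Corollary \ref{cor} and Proposition \ref{pot}. For (iv) we use that $\dim H^0(\Sigma,K_\Sigma^j)=(2j-1)(q-1)$ for $j\ge2$. $\Box$

\medskip\noindent
{\bf Remark 2:} The exponent $\delta$ depends on the constants $N$ and $\theta$ of Lemma \ref{loj}, and we have not tried to optimise it. The theorem describes distances and volumes. It does not give the finer asymptotics of the metric tensor near singular fibres predicted in \cite{GMN}. Coprimality is used to ensure that $M$ is a complete smooth manifold; the singular moduli spaces are not treated here.

\end{document}
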